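\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ep}{\varepsilon}
\newcommand{\del}{\delta}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\sig}{\sigma}
\newcommand{\gam}{\gamma}
\newcommand{\ph}{\varphi}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\intr}{int}

\begin{document}

\title[Birkhoff sections in every dimension]{Birkhoff sections for transitive Anosov flows in every dimension}
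\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any transitive Anosov flow on a closed $n$-manifold, we construct a compact invariant set of topological dimension at most $n-2$ whose complement fibers over the circle, with fibers transverse to the flow and bounded return times. This extends Fried's theorem on Birkhoff sections to all dimensions. The invariant set cannot in general be taken to be a smooth submanifold. From these fibrations we obtain a dense set of continuous time changes that have arithmetic periods and are not topologically mixing, which answers a question of Day. The angular speed of our fibrations has modulus of continuity $O(1/|\log \del|)$, and we prove that this is optimal for every flow without a global cross section. The proof combines small transversals whose boundary points do not return with a duality argument for invariant measures.
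\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected smooth manifold of dimension $n\geq 3$, and let $\ph=(\ph_t)_{t\in\R}$ be a transitive Anosov flow on $M$, generated by a vector field $X$ of class $C^r$ with $1\leq r\leq\infty$. This work is about reducing $\ph$ to a first return map. There are two classical ways of doing so:
\begin{itemize}
\item \emph{Global cross sections}, i.e.\ closed hypersurfaces that are transverse to $X$ and meet every orbit.
\item \emph{Birkhoff sections}, for which the hypersurface may have an invariant boundary, and every orbit off the boundary must cross it within bounded time.
\end{itemize}
Many flows, including all geodesic flows in negative curvature, have no global cross section. For $n=3$, Fried proved that every transitive Anosov flow has a Birkhoff section bounded by finitely many closed orbits \cite{Fried}. The complement of these orbits fibers over the circle, and much of the topological theory of Anosov flows on $3$-manifolds rests on this fibration.

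The problem of finding sections in higher dimensions goes back to Birkhoff; see the discussion in \cite{ChoLee}. The difficulty is the boundary, which has to be an invariant set of codimension two. Closed orbits are too small for this, and the known constructions obtain such a set from a symmetry or from other special features of the flow \cite{MvK,ChoLee}. To our knowledge, no analogue of Fried's theorem has been available for $n>3$, even for geodesic flows of closed hyperbolic manifolds.

As a motivating example, consider the geodesic flow of a closed hyperbolic manifold containing a closed, embedded, two-sided totally geodesic hypersurface $H$. The unit vectors crossing $H$ in a given direction form a hypersurface transverse to the flow, bounded by the invariant submanifold $T^1H$. For surfaces, these are the annuli of Birkhoff \cite{Birkhoff}. When there is no such $H$, there is no evident boundary to use. Indeed, we will see that for some hyperbolic $3$-manifolds no smooth submanifold can serve (Proposition~\ref{prop:weeks}). A general theorem must therefore allow other invariant sets, and we use the following notion.

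\begin{definition}\label{def:book}
An \emph{open book} for $\ph$ is a pair $(K,\Phi)$, where $K\neq M$ is a compact invariant set and $\Phi:M\setminus K\to\R/\Z$ is a $C^r$ map, such that:
\begin{enumerate}
\item[(i)] the derivative $X\Phi$ extends to a positive continuous function $F$ on $M$; and,
\item[(ii)] for each $z\in\R/\Z$, the closure of $\Sigma_z=\Phi^{-1}(z)$ in $M$ is $\Sigma_z\cup K$.
\end{enumerate}
We call $K$ the \emph{binding}, $F$ the \emph{speed}, and the sets $\Sigma_z$ the \emph{pages}.
\end{definition}

By (i), $\Phi$ is a locally trivial fibration, with local trivializations given by flowing from one page to another. Each page is a Birkhoff section: it is a $C^r$ hypersurface transverse to $X$ with frontier $K$, and every orbit outside $K$ crosses it infinitely often in both time directions, with return times between $1/\max F$ and $1/\min F$.

\subsection{Open books for Anosov flows}
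Our first theorem says that open books always exist, and that their normalized speeds are dense. We write $\omega_F(\del)=\sup\{|F(y)-F(y')|:d(y,y')\leq\del\}$ for the modulus of continuity of $F$, and $\int_\gam F$ for the integral of $F$ over one period of a closed orbit $\gam$. Throughout, $\dim$ denotes topological dimension.

\begin{mainthm}[Existence and density of open books]\label{thm:A}
Let $\ph$ be a transitive Anosov flow on a closed connected $n$-manifold $M$. For any positive continuous function $G$ on $M$ and any $\ep>0$, there exists an open book $(K,\Phi)$ for $\ph$, with speed $F$, satisfying the following:
\begin{enumerate}
\item (Codimension two) $\dim K\leq n-2$.
\item (Integrality) $\int_\gam F\in\Z$ for every closed orbit $\gam$, including those in $K$.
\item (Regularity) $\omega_F(\del)=O(1/|\log\del|)$ as $\del\to0$.
\item (Density) $\sup|F/N-G|<\ep$ for some positive integer $N$.
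\end{enumerate}
\end{mainthm}

For instance, take $G=1$. Then the return time is nearly constant, and every closed orbit $\gam\not\subset K$ of period $T_\gam$ satisfies
\[
\left|N^{-1}\#(\gam\cap\Sigma_0)-T_\gam\right|\leq\ep T_\gam .
\]
That is, all these periods are simultaneously approximated by linking numbers with one invariant set. We do not claim that the pages have finite topological type. In particular, for $n=3$ Fried's theorem gives a simpler binding than ours.

Theorem~\ref{thm:A} has consequences for time changes. A positive continuous function $F$ determines a continuous flow $\ph^F$ by the rule
\[
\ph^F_{A(y,t)}(y)=\ph_t(y),\qquad A(y,t)=\int_0^tF(\ph_sy)\,ds .
\]
If $F$ is $C^1$, the Anosov alternative \cite{Anosov,Plante} says that $\ph^F$ is topologically mixing unless it is a suspension with constant roof. For continuous $F$, this fails near every time change of every transitive Anosov flow.

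\begin{maincor}\label{cor:B}
Let $\ph$ be a transitive Anosov flow. There is a uniformly dense set of positive continuous functions $F$ such that:
\begin{enumerate}
\item the periods of $\ph^F$ lie in a discrete subgroup of $\R$;
\item $\ph^F$ is not topologically weakly mixing, hence not topologically mixing; and,
\item no fully supported ergodic probability measure of $\ph^F$ is weakly mixing.
\end{enumerate}
\end{maincor}

Day asked whether a suspension flow over a connected base that is not topologically mixing must have a roof function cohomologous to a constant \cite[Section~3]{Day}. It follows that the answer is negative, already over a hyperbolic automorphism of the $2$-torus; see Proposition~\ref{prop:roof}.

Our second theorem shows that items (1) and (3) of Theorem~\ref{thm:A} cannot be improved.

\begin{mainthm}[Sharpness]\label{thm:C}
Let $\ph$ be a transitive Anosov flow on a closed connected $n$-manifold, and suppose that $\ph$ has no global cross section. Then every open book $(K,\Phi)$ for $\ph$, with speed $F$, satisfies
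\[
\dim K=n-2\qquad\text{and}\qquad\limsup_{\del\to0}\,\omega_F(\del)\,|\log\del|>0 .
\]
\end{mainthm}

This applies to all transitive Anosov Reeb flows, since a global cross section would be a closed manifold with an exact symplectic form. The second conclusion excludes more than the H\"older and Dini classes. For example, it rules out the modulus $1/(|\log\del|\log|\log\del|)$.

\subsection{Related work}
In dimension three, Brunella extended Fried's theorem to transitive expansive flows \cite{Brunella}. Birkhoff sections for generic Reeb flows were constructed in \cite{CM,CDHR}, and a recent preprint treats all Reeb flows on closed $3$-manifolds \cite{AllReeb}. See \cite{HS} for a survey, and \cite{BHS} for relations between periods and linking numbers in that setting.

In arbitrary dimension, global cross sections are characterized by the work of Schwartzman \cite{Schwartzman}, and Marty has classified the compact transverse hypersurfaces that need not meet every orbit \cite{Marty}. Sections with smooth binding were found by Moreno--van Koert for the spatial restricted three-body problem \cite{MvK}, and by Cho--Lee for geodesic flows of certain convex hypersurfaces \cite{ChoLee}. On the other hand, invariant submanifolds of Anosov systems are subject to strong restrictions; see Zeghib \cite{Zeghib}.

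Continuous time changes with integer periods were constructed by Cantrell, Mart\'inez-Granado and Reyes \cite{CMR} for geodesic flows of closed negatively curved manifolds and of torsion-free hyperbolic groups, using invariant metrics on the group. Corollary~\ref{cor:B} covers every transitive Anosov flow by a different method. It also comes with a modulus of continuity, and with an eigenfunction on an open dense set, which is what prevents mixing. For suspensions over shift spaces, density of the non-mixing roof functions was proved by Day \cite{Day} using locally constant roofs, which are not available over a connected base.

\subsection{Nice sets}
Like Fried, we build a section as a sum of small pieces. Each of our pieces comes from an open subset $D$ of a transversal such that every point of $\partial D$ eventually stays away from the transversal, in the future or in the past. We call these sets \emph{nice}, by analogy with the nice sets of one-dimensional dynamics \cite{Martens,PRL}. They exist because every unstable path contains a point whose orbit avoids a small ball, an idea familiar from \cite{Hancock,Mane,Dolgopyat}.

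The number of crossings of $D$ is an integer, but it jumps at $\partial D$. We record each crossing by letting an angle make one full turn, during a time interval that becomes long, and is suitably shifted, as the crossing approaches $\partial D$. The angle is then regular outside a proper compact invariant set, and its speed is continuous on all of $M$. A Hahn--Banach argument, in the spirit of Schwartzman and Sullivan \cite{Schwartzman,Sullivan}, shows that these speeds together with coboundaries span a dense space of functions.

\subsection*{Organization}
Section~\ref{sec:prelim} collects background on Anosov flows, invariant sets and invariant measures. In Section~\ref{sec:construction} we prove Theorem~\ref{thm:A}, assuming the existence of nice sets. Theorem~\ref{thm:C} is proved in Section~\ref{sec:sharp}. In Section~\ref{sec:examples} we deduce Corollary~\ref{cor:B} and give the examples mentioned above. Nice sets are constructed in Section~\ref{sec:nice}.

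\section{Preliminaries}\label{sec:prelim}

We fix a Riemannian metric on $M$, with distance $d$ and open balls $B(p,\rho)$. The letter $C$ denotes a positive constant that may change from line to line.

\subsection{Anosov flows}\label{subsec:anosov}
We refer to \cite{FH} for the standard facts in this subsection. Let $TM=E^s\oplus\R X\oplus E^u$ be the Anosov splitting. Fix $C_0\geq1$ and $0<\lam\leq\Lam$ such that
\[
\|D\ph_t|_{E^s}\|,\ \|D\ph_{-t}|_{E^u}\|\leq C_0e^{-\lam t},\qquad \|D\ph_{\pm t}\|\leq e^{\Lam t}\qquad\text{for }t\geq0 .
\]
We write $W^s(y),W^u(y)$ for the strong stable and unstable leaves, $d^s,d^u$ for their intrinsic distances, and $B^s(y,\sig),B^u(y,\sig)$ for the corresponding open balls. The weak leaves are the flow saturations of the strong ones. Local leaves are uniformly embedded $C^1$ discs that vary continuously. This gives the first two properties below, each of which also holds with time reversed. The third is the local product structure.

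\begin{enumerate}
\item[(H1)] There is $\sig_*>0$ such that for each $\eta>0$ there is $\rho>0$ as follows. If $d^u(y,y')\leq\sig_*$, $|t|\leq\sig_*$ and $d(y,\ph_ty')<2\rho$, then $d^u(y,y')<\eta$.
\item[(H2)] If a path in a weak stable leaf has sufficiently small diameter $\del$ in $M$, then its image under $\ph_t$ has diameter at most $C\del$ for all $t\geq0$.
\item[(H3)] For any $p\in M$ and $\ep>0$ there is an \emph{$\ep$-box} at $p$. This consists of open balls $B^u\subset W^u(p)$ and $B^s\subset W^s(p)$ centered at $p$, an open interval $J\ni0$, and a homeomorphism $h$ from $B^u\times B^s\times J$ onto an open neighborhood of $p$, with $h(p,p,0)=p$ and $h(u,v,t)=\ph_th(u,v,0)$. For some continuous $\tau:B^u\times B^s\to J$ we have
\[
h(u,v,0)\in B^s(u,\ep),\qquad h(u,v,\tau(u,v))\in B^u(v,\ep).
\]
Moreover, each point $y$ of the box with first two coordinates $(u,v)$ satisfies
\begin{equation}\label{eq:shadow}
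d(\ph_ty,\ph_tu)<\ep\quad\text{and}\quad d(\ph_{-t}y,\ph_{-t}v)<\ep\qquad\text{for all }t\geq0.
\end{equation}
\end{enumerate}

By transitivity, the points with dense forward orbit are dense in $M$. They form a union of weak stable leaves, so by (H3) they are dense in every strong unstable leaf. Similarly, the points with dense backward orbit are dense in every strong stable leaf.

\subsection{Invariant sets}\label{subsec:invariant}
We use three facts from dimension theory \cite[Chapters~III and~IV]{HW}. A subset of an $m$-manifold with empty interior has dimension at most $m-1$. Dimension is subadditive under products. Finally, if $A$ is a closed subset of a connected $n$-manifold and $\dim A\leq n-2$, then the complement of $A$ is connected and dense.

Let $K\neq M$ be a non-empty compact invariant set, and choose $\ep>0$ so that the open set $O=\{y:d(y,K)>3\ep\}$ is non-empty. Given an $\ep$-box, we set
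\[
G^u=\{u\in B^u:\ph_tu\in O\text{ for some }t\geq0\},\quad
G^s=\{v\in B^s:\ph_{-t}v\in O\text{ for some }t\geq0\}.
\]
These sets are open and dense in $B^u$ and $B^s$. By \eqref{eq:shadow}, the part of $K$ in the box is contained in
\begin{equation}\label{eq:A}
A=h\big((B^u\setminus G^u)\times(B^s\setminus G^s)\times J\big),
\end{equation}
and $\dim A\leq(\dim E^u-1)+(\dim E^s-1)+1=n-2$. This proves the following lemma; compare Hirsch \cite{Hirsch} for diffeomorphisms.

\begin{lemma}\label{lem:dim}
If $K\neq M$ is compact and invariant, then $\dim K\leq n-2$. In particular, $V\setminus K$ is connected and dense in $V$ for every connected open set $V\subset M$.
\end{lemma}

Note also that a finite union of proper compact invariant sets is proper, since none of them contains a dense orbit.

\subsection{Invariant measures and cross sections}
We use the following two results.

\begin{theorem}[Schwartzman \cite{Schwartzman}]\label{thm:schwartzman}
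Suppose that a smooth map $\Phi_0:M\to\R/\Z$ satisfies $\int X\Phi_0\,d\mu>0$ for every invariant probability measure $\mu$. Then $\ph$ has a global cross section.
\end{theorem}

\begin{theorem}[Sigmund \cite{Sigmund}; see also \cite{CS}]\label{thm:sigmund}
For a transitive Anosov flow, the fully supported ergodic probability measures are weak$^\ast$ dense in the space of invariant probability measures.
\end{theorem}

\subsection{Regularized distances}
By Whitney's construction \cite[Chapter~VI, Theorem~2]{Stein}, each non-empty closed set $E\subset\R^m$ admits a smooth function on $\R^m\setminus E$ that has bounded gradient and is comparable to the distance $d_E$ to $E$. Taking logarithms, on any bounded subset of $\R^m\setminus E$ we obtain, for each $c>0$, a smooth function $q$ with
\begin{equation}\label{eq:whitney}
q\geq1,\qquad|q-c\log(1/d_E)|\leq C,\qquad|\nabla q|\leq C/d_E .
\end{equation}
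The same holds for closed subsets of $M$, by embedding $M$ in a Euclidean space.

\section{Construction of the open books}\label{sec:construction}

In this section we prove Theorem~\ref{thm:A}. We use Proposition~\ref{prop:nice} below, whose proof is given in Section~\ref{sec:nice}. We say that a function $F$ on $M$ is \emph{logarithmically continuous} if $\omega_F(\del)=O(1/|\log\del|)$ as $\del\to 0$. These functions form a vector space containing the Lipschitz functions.

\subsection{Nice sets and their speeds}
Given $\rho>0$, a \emph{$\rho$-transversal} at $p\in M$ is a smoothly embedded closed $(n-1)$-disc $S\subset B(p,\rho/4)$ that is transverse to $X$ and has $p$ in its interior. We fix $\kappa>0$ so that $(x,t)\mapsto\ph_tx$ is injective on $S\times[-\kappa,\kappa]$. We identify $S$ with a Euclidean ball of diameter $1$.

\begin{definition}\label{def:nice}
An open set $D\subset S$ with $\ov D\subset\intr S$ is \emph{nice} if there is $T>0$ such that $\partial D=\partial^+D\cup\partial^-D$, where
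\[
\partial^\pm D=\{x\in\partial D:\ph_{\pm t}x\notin B(p,\rho/2)\text{ for all }t\geq T\}.
\]
\end{definition}

The sets $\partial^\pm D$ are closed and need not be disjoint. A finite union of nice sets is nice.

\begin{proposition}\label{prop:nice}
There exists $\rho>0$ such that, for every $p\in M$ and every $\rho$-transversal $S$ at $p$, the nice sets form a basis for the topology of $\intr S$.
\end{proposition}

We fix this $\rho$ for the rest of the section. The map $P:\intr S\times\R\to M$ given by $P(x,s)=\ph_sx$ is a local $C^r$ diffeomorphism. If $\mu$ is a finite invariant measure, its pullback under $P$ is invariant under translations of $\R$. Hence it equals $\mu_S\otimes ds$ for a finite measure $\mu_S$ on $\intr S$. We extend the notation $\mu_S$ to signed invariant measures by linearity.

The main step in the proof of Theorem~\ref{thm:A} is the following.

\begin{proposition}\label{prop:piece}
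For every nice set $D\subset S$ there exist a compact invariant set $K_D\neq M$, a $C^r$ map $\Phi_D:M\setminus K_D\to\R/\Z$, and a logarithmically continuous function $F_D$ on $M$ such that:
\begin{enumerate}
\item $X\Phi_D=F_D$ on $M\setminus K_D$; and,
\item $\int F_D\,d\mu=\mu_S(D)$ for every finite signed invariant measure $\mu$. In particular, $\int_\gam F_D=\#(\gam\cap D)$ for every closed orbit $\gam$.
\end{enumerate}
\end{proposition}

We first define these objects. Let $U=B(p,\rho/4)\supset S$. For $x\in D$, let $\del_\pm(x)$ be the Euclidean distance from $x$ to $\partial^\pm D$, taken to be $1$ if that set is empty. Thus $\min\{\del_+,\del_-\}$ is the distance to $\partial D$. By \eqref{eq:whitney}, there are smooth functions $a,b:D\to[1,\infty)$ such that
\begin{equation}\label{eq:ab}
\Big|a-\frac{\log(1/\del_+)}{4\Lam}\Big|,\ \Big|b-\frac{\log(1/\del_-)}{4\Lam}\Big|\leq C,\qquad|\nabla a|\leq\frac C{\del_+},\quad|\nabla b|\leq\frac C{\del_-}.
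\end{equation}
We set $\ell=a+b$, so that $\ell(x)\to\infty$ as $x\to\partial D$.

\begin{lemma}\label{lem:window}
After increasing $T$, for all $x\in D$ we have
\[
\ph_tx\notin U\qquad\text{whenever }T\leq t\leq2a(x)\text{ or }-2b(x)\leq t\leq-T.
\]
\end{lemma}

\begin{proof}
Suppose that $\del_+(x)$ is small, and let $x_0$ be a closest point of $\partial^+D$. For $0\leq t\leq2a(x)$ we have
\[
d(\ph_tx,\ph_tx_0)\leq Ce^{2\Lam a(x)}\del_+(x)\leq C\del_+(x)^{1/2}<\rho/4 .
\]
If also $t\geq T$, then $\ph_tx_0\notin B(p,\rho/2)$, and so $\ph_tx\notin U$. On the remaining points of $D$ the function $a$ is bounded, and we increase $T$ so that the assertion is vacuous there. Negative times are treated in the same way.
\end{proof}

From now on $T$ is as in the lemma, while $\partial^\pm D$, $a$ and $b$ are kept unchanged. We define
\[
K_D=\{y\in M:|t-t'|\leq2T\text{ whenever }\ph_ty\in U\text{ and }\ph_{t'}y\in U\}.
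\]
This set is invariant, it is closed because $U$ is open, and it contains no dense orbit.

Let $\chi:\R\to[0,1]$ be smooth and non-decreasing, equal to $0$ on $(-\infty,-1/2]$ and to $1$ on $[1/2,\infty)$. On $D\times\R$ we consider the functions
\[
\Theta(x,s)=\chi\Big(\frac{2s-a(x)+b(x)}{\ell(x)}\Big),\qquad k(x,s)=\partial_s\Theta(x,s).
\]
Then $0\leq k\leq C/\ell$ and $\int k(x,s)\,ds=1$. Outside the set
\[
E=\Big\{(x,s)\in D\times\R:\frac{a(x)-3b(x)}4\leq s\leq\frac{3a(x)-b(x)}4\Big\}
\]
we have $k=0$ and $\Theta\in\{0,1\}$. Note that $-b(x)\leq s\leq a(x)$ on $E$.

A \emph{crossing} of $y\in M$ is a pair $(x,s)\in D\times\R$ with $\ph_sx=y$. It is \emph{active} if it belongs to $E$. Distinct crossings of $y$ have times $s$ that differ by more than $\kappa$. We define
\[
F_D(y)=\sum k(x,s),\qquad\Phi_D(y)=\sum\Theta(x,s)\pmod 1,
\]
where both sums run over the active crossings of $y$. Including other crossings changes neither of them. The sums are finite by the first part of the next lemma.

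\begin{lemma}\label{lem:proper}
The following hold.
\begin{enumerate}
\item Each point of $M$ has at most $2(T/\kappa+1)$ active crossings.
\item If $V\subset M\setminus K_D$ is compact, then $E\cap P^{-1}(V)$ is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(x,s)$ and $(x',s')$ be active crossings of the same point, with $0\leq s'<s$. Then $\ph_{s-s'}x=x'\in U$ and $s-s'\leq a(x)$, so Lemma~\ref{lem:window} gives $s-s'<T$. Hence at most $T/\kappa+1$ active crossings have $s\geq0$. The same bound holds for $s\leq0$, which proves (1).

For (2), take $(x_j,s_j)\in E$ with $y_j=\ph_{s_j}x_j\in V$. We may assume that $x_j\to x\in\ov D$ and $y_j\to y\in V$. If $x\in D$, then $(s_j)$ is bounded, and a subsequence of $(x_j,s_j)$ converges in $E\cap P^{-1}(V)$.

Suppose instead that $x\in\partial D$, so that $\ell(x_j)\to\infty$. The definition of $E$ gives
\[
2a(x_j)-s_j\geq\ell(x_j)/4,\qquad2b(x_j)+s_j\geq\ell(x_j)/4 .
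\]
By Lemma~\ref{lem:window}, if $|t|\leq\ell(x_j)/4$ and $\ph_ty_j\in U$, then $|t+s_j|<T$. Now if $\ph_ty$ and $\ph_{t'}y$ lie in $U$, the same is true of $\ph_ty_j$ and $\ph_{t'}y_j$ for large $j$. Thus $|t-t'|\leq2T$. This shows that $y\in K_D$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:modulus}
The function $F_D$ is logarithmically continuous.
\end{lemma}

\begin{proof}
Let $d(y,y')\leq\del$ with $\del$ small, and put $R=|\log\del|/(10\Lam)$. By Lemma~\ref{lem:proper}~(1), the active crossings of $y$ with $\ell(x)>R$ contribute at most $C/R$ to $F_D(y)$.

Consider an active crossing $(x,s)$ of $y$ with $\ell(x)\leq R$. Then $|s|\leq R$, and \eqref{eq:ab} gives
\[
\del_\pm(x)\geq C^{-1}e^{-4\Lam R}=C^{-1}\del^{2/5}.
\]
We also have $d(x,\ph_{-s}y')\leq e^{\Lam R}\del=\del^{9/10}$. Using flow box coordinates around the compact set $\ov D$, we find $(x',s')\in S\times\R$ such that
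\[
\ph_{s'}x'=y',\qquad|x-x'|+|s-s'|\leq C\del^{9/10}.
\]
For small $\del$, the segment from $x$ to $x'$ lies in $D$, and $\del_\pm\geq C^{-1}\del^{2/5}$ along it. By \eqref{eq:ab}, the values of $a$ and of $b$ at its endpoints differ by at most $C\del^{1/2}$. Since $\chi'$ has compact support, the expression
\[
k=\frac2{a+b}\,\chi'\Big(\frac{2s-a+b}{a+b}\Big)
\]
is a Lipschitz function of $(a,b,s)\in[1,\infty)^2\times\R$. Hence $|k(x,s)-k(x',s')|\leq C\del^{1/2}$.

As $|s-s'|<\kappa/2$, distinct crossings of $y$ give distinct crossings of $y'$. Using $k\geq0$ and Lemma~\ref{lem:proper}~(1) again, we obtain
\[
F_D(y)\leq F_D(y')+C\del^{1/2}+C/R .
\]
Exchanging $y$ and $y'$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:piece}]
Let $y\notin K_D$, with active crossings $e_1,\dots,e_m$. Choose local inverses $P_1^{-1},\dots,P_m^{-1}$ of $P$, defined near $y$, with disjoint images and with $P_i^{-1}(y)=e_i$. By Lemma~\ref{lem:proper}~(2), every active crossing of a point $y'$ close enough to $y$ is among the $P_i^{-1}(y')$. Therefore, near $y$ we have
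\[
\Phi_D=\sum_i\Theta\circ P_i^{-1}\pmod1,\qquad F_D=\sum_ik\circ P_i^{-1}.
\]
Since $P$ sends $\partial_s$ to $X$, the map $\Phi_D$ is $C^r$ on $M\setminus K_D$ and satisfies (1).

The positive and negative parts of an invariant signed measure are invariant, so it suffices to prove (2) for $\mu\geq0$. As $F_D$ is the sum of $k$ over the fibers of $P$, we get
\[
\int F_D\,d\mu=\int_D\int_\R k(x,s)\,ds\,d\mu_S(x)=\mu_S(D).
\]
If $\mu$ is the time measure on a closed orbit $\gam$, then $\mu_S$ is the counting measure on $\gam\cap\intr S$. Logarithmic continuity is Lemma~\ref{lem:modulus}.
\end{proof}

\subsection{Density of the speeds}
Let $\mathcal R$ be the additive group of functions of the form
\begin{equation}\label{eq:R}
Xg+\sum_{i=1}^jm_iF_{D_i},
\end{equation}
where $g\in C^\infty(M)$, $m_i\in\Z$, and the $D_i$ are nice subsets of $\rho$-transversals at arbitrary points.

\begin{proposition}\label{prop:dense}
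The set $\{F/N:F\in\mathcal R,\ N\in\Z_{>0}\}$ is uniformly dense in $C(M)$.
\end{proposition}

\begin{proof}
This set is a vector space over $\Q$, so its closure is a real subspace. By the Hahn--Banach theorem, it is enough to show that a finite signed measure $\mu$ annihilating $\mathcal R$ is zero.

We have $\int Xg\,d\mu=0$ for all smooth $g$, and hence for all $g$ of class $C^1$. Applying this to $g\circ\ph_t$ shows that $\int g\circ\ph_t\,d\mu$ does not depend on $t$, so $\mu$ is invariant.

Let $S$ be a $\rho$-transversal at $p$. By Proposition~\ref{prop:piece}, $\mu_S(D)=0$ for every nice set $D\subset S$. By Proposition~\ref{prop:nice}, every open subset of $\intr S$ is the union of an increasing sequence of nice sets. Thus $\mu_S$ vanishes on open sets, and so $\mu_S=0$. It follows that $\mu$ vanishes on a neighborhood of $p$. Since $p$ is arbitrary, $\mu=0$.
\end{proof}

\subsection{The frontier of the pages}
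To obtain condition (ii) of Definition~\ref{def:book}, we make the pages spiral slowly towards the binding.

\begin{lemma}\label{lem:frontier}
Let $K\neq M$ be a non-empty compact invariant set, and let $\Phi:M\setminus K\to\R/\Z$ be continuous. There exists a $C^r$ function $g_0:M\setminus K\to\R$ such that:
\begin{enumerate}
\item the function $H$ equal to $Xg_0$ on $M\setminus K$ and to $0$ on $K$ is logarithmically continuous; and,
\item for all but countably many $c\in\R$, every fiber of $\Phi+cg_0$ accumulates at every point of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ satisfy \eqref{eq:whitney} on $M\setminus K$, with constant $1$ in front of the logarithm. Let $\beta$ be a smooth probability density supported in $[-1,1]$, and set
\[
w=\int\beta(t)\,q\circ\ph_t\,dt,\qquad g_0=\log w .
\]
Since $K$ is invariant, $e^{-\Lam}\leq d_K(\ph_ty)/d_K(y)\leq e^\Lam$ for $|t|\leq1$. Therefore $w$ also satisfies \eqref{eq:whitney}. Moreover,
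\[
Xw=-\int\beta'(t)\,(q\circ\ph_t-q)\,dt
\]
is bounded and has gradient at most $C/d_K$. Hence $H=Xw/w$ satisfies $|H|\leq C/w$ and $|\nabla H|\leq C/d_K$ outside $K$.

Let $d(y,y')\leq\del$ with $\del$ small. If $d_K(y)\leq\del^{1/2}$, then $|H(y)|$ and $|H(y')|$ are both at most $C/|\log\del|$. Otherwise, the gradient bound gives $|H(y)-H(y')|\leq C\del^{1/2}$. This proves (1).

For (2), let $V$ be a connected open set meeting $K$. By Lemma~\ref{lem:dim}, $V\setminus K$ is connected and dense in $V$, and so $g_0$ is unbounded on it. If $\Phi+cg_0$ omits a value on $V\setminus K$, then it has a bounded continuous real lift there. This can happen for at most one $c$. Indeed, the lifts for $c$ and $c'$ would differ by $(c-c')g_0$ plus a constant. Letting $V$ run over a countable basis proves (2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

\begin{proof}
We may assume that $\ep<\min G$. By Proposition~\ref{prop:dense}, there exist a positive integer $N$ and a function $F_1$ as in \eqref{eq:R} with $\sup|F_1/N-G|<\ep$. Let
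\[
K=\bigcup_iK_{D_i},\qquad\Phi_1=g+\sum_im_i\Phi_{D_i}\pmod1 .
\]
Then $K\neq M$ is compact and invariant, and $\dim K\leq n-2$ by Lemma~\ref{lem:dim}. By Proposition~\ref{prop:piece}, the map $\Phi_1$ is $C^r$ on $M\setminus K$ with $X\Phi_1=F_1$. The function $F_1$ is logarithmically continuous and has an integer integral over every closed orbit. It is positive because $\ep<\min G$.

If $K$ is empty we are done. Otherwise, apply Lemma~\ref{lem:frontier} to $\Phi_1$, and set $\Phi=\Phi_1+cg_0$ and $F=F_1+cH$. We choose $c$ outside the exceptional set, and so small that $\sup|F/N-G|<\ep$. Then $(K,\Phi)$ is an open book with logarithmically continuous speed $F$. Finally, $\int_\gam H=0$ for every closed orbit $\gam$, since either $\gam\subset K$ or $H=Xg_0$ along $\gam$. Hence $\int_\gam F\in\Z$.
\end{proof}

\section{Size of the binding and regularity of the speed}\label{sec:sharp}

In this section we prove Theorem~\ref{thm:C}. We fix an open book $(K,\Phi)$ with speed $F$. We say that $\Phi$ \emph{lifts near} $p\in M$ if there is an open neighborhood $V$ of $p$ such that $\Phi$ has a continuous lift $V\setminus K\to\R$. This is automatic for $p\notin K$.

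\subsection{Removing the binding}

\begin{lemma}\label{lem:extend}
If $\Phi$ lifts near every point of $M$, then $\ph$ has a global cross section.
\end{lemma}

\begin{proof}
Take a finite open cover $(V_i)$ of $M$ with lifts $\widetilde\Phi_i:V_i\setminus K\to\R$, and a smooth partition of unity $(\zeta_i)$ subordinate to it. By Lemma~\ref{lem:dim}, $\widetilde\Phi_i-\widetilde\Phi_j$ extends to a locally constant function $n_{ij}:V_i\cap V_j\to\Z$, and $n_{ij}-n_{lj}=n_{il}$ on triple intersections. Thus the functions $\sum_j\zeta_jn_{ij}$ on the sets $V_i$ define a smooth map $\Phi_0:M\to\R/\Z$. On $M\setminus K$ we have $\Phi=\Phi_0+g$, where $g=\sum_j\zeta_j\widetilde\Phi_j$ is real valued. Hence $F-X\Phi_0=Xg$ on $M\setminus K$.

Let $\mu$ be a fully supported ergodic probability measure, so that $\mu(K)=0$. By the ergodic theorem, for $\mu$-almost every $y$ we have
\[
\frac{g(\ph_ty)-g(y)}t\to\int(F-X\Phi_0)\,d\mu\qquad\text{as }t\to\infty .
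\]
Almost every $y$ is recurrent and $g$ is continuous at $y$, so this limit is zero. Therefore $\int X\Phi_0\,d\mu\geq\min F>0$. By Theorem~\ref{thm:sigmund}, the same bound holds for all invariant probability measures, and Theorem~\ref{thm:schwartzman} applies.
\end{proof}

\subsection{Winding around rectangles}

\begin{proposition}\label{prop:lift}
If $\omega_F(\del)|\log\del|\to0$ as $\del\to0$, then $\Phi$ lifts near every point of $K$.
\end{proposition}

Fix $p\in K$ and an $\ep$-box at $p$, and let $O,G^u,G^s$ be as in Section~\ref{subsec:invariant}. For a path $\alpha$ in $M\setminus K$ from $y$ to $y'$, let $\var(\alpha)$ be the increment of a continuous lift of $\Phi$ along $\alpha$. Since $X\Phi=F$, we have
\begin{equation}\label{eq:var}
\var(\ph_t\alpha)-\var(\alpha)=\int_0^t\big(F(\ph_sy')-F(\ph_sy)\big)\,ds .
\end{equation}

Given $u,u'\in G^u$ and $v,v'\in G^s$, choose a path $\alpha^u$ in $B^u$ from $u$ to $u'$ and a path $\alpha^s$ in $B^s$ from $v$ to $v'$. The boundary of the rectangle $h(\alpha^u\times\alpha^s\times\{0\})$ is a loop in $M\setminus K$. We let $w(u,u';v,v')\in\Z$ be the value of $\var$ on this loop. It does not depend on the paths, because $B^u$ and $B^s$ are contractible. It is additive under concatenation in each pair of variables. It vanishes if $u,u'$ lie in the same component of $G^u$, or if $v,v'$ lie in the same component of $G^s$, since the whole rectangle can then be chosen disjoint from $K$.

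Every ball $B^u(y,1)$ contains a point whose forward orbit enters $O$. By compactness of $M$ and continuity of the leaves, this point can be chosen to enter $O$ within a time $L_0$ independent of $y$. Apply this to $y=\ph_mu$, for $u\in B^u$ and $m\geq0$. We obtain a point $u[m]\in W^u(u)$ such that
\begin{equation}\label{eq:approx}
d^u(u,u[m])\leq C_0e^{-\lam m},\qquad\ph_tu[m]\in O\ \text{ for some }t\in[m,m+L_0].
\end{equation}
Reversing time, and increasing $L_0$ if needed, we similarly define $v[m]\in W^s(v)$ for $v\in B^s$.

Let $m_0$ be large, to be chosen below, and set $m_j=2^jm_0$. Put
\[
B^u_0=B^u(p,e^{-\lam m_0}),\qquad B^s_0=B^s(p,e^{-\lam m_0}).
\]
Let $u_0$ and $v_0$ be the points $p[m_0]$ in $W^u(p)$ and in $W^s(p)$, respectively. Given $u\in B_0^u\cap G^u$ and $v\in B^s_0\cap G^s$, we set $u_j=u[m_j]$ and $v_j=v[m_j]$ for $j\geq1$. Then
\[
d^u(u_j,u_{j+1}),\ d^s(v_j,v_{j+1})\leq3C_0e^{-\lam m_j}\qquad\text{for all }j\geq0 .
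\]
For $m_0$ large, all these points lie in $G^u$ or $G^s$, and shortest paths in the leaf between consecutive ones stay in $B^u$ or $B^s$.

\begin{lemma}\label{lem:winding}
Assume that $\omega_F(\del)|\log\del|\to0$. If $m_0$ is large enough, then for all $u,v$ as above we have $w(u_j,u_{j+1};v_l,v_{l+1})=0$ for all $j,l\geq0$.
\end{lemma}

\begin{proof}
Suppose first that $j\geq l$, and write $m=m_j$. We form the rectangle using shortest paths $\alpha^u$ and $\alpha^s$, and flow it for time $t_*=\lam m/(2\Lam)\leq m/2$. The path $\ph_{t_*}\alpha^u$ has length at most $3C_0e^{-\lam m/2}$. By (H3), every point of the flowed rectangle is within $C_0\ep e^{-\lam t_*}$ of this path. Thus the flowed rectangle has diameter at most $Ce^{-cm}$, where $c=\lam^2/(2\Lam)$. The integer $w$ is the signed sum of $\var$ over its four sides.

Let $\alpha$ be the flowed side corresponding to $u_j$ or to $u_{j+1}$. It lies in a weak stable leaf, so by (H2) all its forward images have diameter at most $Ce^{-cm}$. By \eqref{eq:approx} and \eqref{eq:shadow}, and since $t_*\leq m$, there is $t\in[0,2m+L_0]$ such that $\ph_t\alpha$ lies in the compact set $Q=\{y:d(y,K)\geq2\ep\}$.

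Now let $\alpha$ be the flowed side corresponding to $v_l$ or to $v_{l+1}$. It lies in a weak unstable leaf, so all its backward images have diameter at most $Ce^{-cm}$. Since $m_{l+1}\leq2m$, there is $t\in[-3m-L_0,0]$ such that $\ph_t\alpha\subset Q$.

In both cases, \eqref{eq:var} gives
\[
|\var(\alpha)|\leq|\var(\ph_t\alpha)|+(3m+L_0)\,\omega_F(Ce^{-cm}).
\]
As $m\to\infty$, the first term tends to zero because $\Phi$ is uniformly continuous on $Q$, and the second by hypothesis. Both estimates are uniform in $u$ and $v$. For $m_0$ large we conclude that $|w|<1$, so $w=0$.

If $l>j$, we use instead the rectangle parametrized by $(u',v')\mapsto h(u',v',\tau(u',v'))$. Its boundary is homotopic to the previous one along flow lines, hence in $M\setminus K$. The same argument then applies with time reversed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Let $u\in B^u_0\cap G^u$ and $v\in B_0^s\cap G^s$. For large $j$, the point $u_j$ lies in the same component of $G^u$ as $u$, and likewise for $v_j$ and $v$. By additivity and Lemma~\ref{lem:winding},
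\begin{equation}\label{eq:wzero}
w(u_0,u;v_0,v)=0 .
\end{equation}

Identify $(u,v)$ with $h(u,v,0)$, and fix a real lift of $\Phi(u_0,v_0)$. We obtain a continuous lift of $\Phi$ on $G^u\times B^s$ by continuing first along $B^u\times\{v_0\}$ and then along $\{u\}\times B^s$. Continuing in the opposite order gives a continuous lift on $B^u\times G^s$. By \eqref{eq:wzero}, the two lifts agree at the points of $B_0^u\times B_0^s$ where both are defined.

Extending along the flow, we get a continuous lift on $V\setminus A$, where $V=h(B_0^u\times B_0^s\times J)$ and $A$ is the set \eqref{eq:A}. If $B\subset V\setminus K$ is a small ball, then $\Phi$ has a lift on $B$. The set $B\setminus A$ is connected and dense in $B$, so this lift can be chosen to agree with the previous one on $B\setminus A$. Hence the lift extends continuously to $V\setminus K$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

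\begin{proof}
By Lemma~\ref{lem:extend}, there is a point $p\in K$ near which $\Phi$ does not lift. Proposition~\ref{prop:lift} then gives the assertion about $\omega_F$.

We know that $\dim K\leq n-2$. Suppose that $\dim K\leq n-3$, and let $V$ be a neighborhood of $p$ homeomorphic to $\R^n$. By Alexander duality,
\[
H_1(V\setminus K;\Z)\cong\check H^{n-2}_c(K\cap V;\Z)=0 .
\]
Thus $\Phi$ has degree zero on every loop in $V\setminus K$, and so it lifts near $p$. This is a contradiction.
\end{proof}

\section{Examples}\label{sec:examples}

In this section we apply the two theorems to time changes, and we exhibit a geodesic flow with no smooth binding.

\subsection{Time changes that are not mixing}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Given $G$ and $\ep$, take $(K,\Phi)$, $F$ and $N$ from Theorem~\ref{thm:A}, and let $\psi=\ph^{F/N}$. The period of a closed orbit $\gam$ under $\psi$ is $N^{-1}\int_\gam F\in N^{-1}\Z$, which proves (1). For $y\notin K$ we have
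\begin{equation}\label{eq:eigen}
\Phi(\psi_ty)=\Phi(y)+Nt .
\end{equation}
Thus $(y,y')\mapsto\Phi(y)-\Phi(y')$ is a continuous, non-constant, invariant function on the invariant open set $(M\setminus K)^2$. It follows that $\psi\times\psi$ is not transitive, which is (2). A fully supported ergodic measure gives no mass to $K$. By \eqref{eq:eigen}, $e^{2\pi i\Phi}$ is an eigenfunction for this measure with non-zero frequency, which proves (3).
\end{proof}

\begin{proposition}\label{prop:roof}
Let $f$ be a smooth transitive Anosov diffeomorphism of a closed connected manifold $Y$. The roof functions whose suspension flows over $f$ are not topologically mixing are dense among positive continuous functions on $Y$. In particular, some of them are not cohomologous to a constant.
\end{proposition}

\begin{proof}
Let $\ph$ be the suspension flow with roof $1$, and let $R$ be a positive continuous function on $Y$. Choose $0<c<\min R$ and a continuous probability density $\beta$ compactly supported in $(0,1)$. For $x\in Y$ and $0\leq t\leq1$, define
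\[
G(\ph_tx)=c+(R(x)-c)\beta(t).
\]
Then $G$ is positive and continuous, and $\int_0^1G(\ph_tx)\,dt=R(x)$. By Corollary~\ref{cor:B}, there is $F$ arbitrarily close to $G$ such that $\ph^F$ is not topologically mixing. This flow is conjugate to the suspension with roof $R'(x)=\int_0^1F(\ph_tx)\,dt$, and $\sup|R'-R|\leq\sup|F-G|$.

For the last assertion, choose $R$ with different averages over two periodic orbits of $f$. Any nearby $R'$ has the same property, so it is not cohomologous to a constant.
\end{proof}

\subsection{A geodesic flow with no smooth binding}

\begin{proposition}\label{prop:weeks}
No open book for the geodesic flow of the Weeks manifold has a binding that is a finite disjoint union of closed $C^2$ submanifolds.
\end{proposition}

\begin{proof}
The Weeks manifold is a closed orientable hyperbolic $3$-manifold, so here $n=5$. Its invariant trace field is a non-real cubic field, and its invariant quaternion algebra is ramified at the real place \cite{MR}.

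We first recall why no closed geodesic has complex length $l+i\theta$ with $\theta\in\pi\Z$; see \cite[Theorem~5.3.1]{MR}. The corresponding matrix $g$ would satisfy $\tr(g^2)=\pm2\cosh l$. This is a real element of the invariant trace field, hence a rational number. Ramification at the real place then forces $|\tr(g^2)|\leq2$, which is absurd.

The linearized return map of a closed orbit acts on $E^u$ and $E^s$ with eigenvalues $e^{l\pm i\theta}$ and $e^{-l\pm i\theta}$. These are not real, so its only invariant $2$-planes are $E^u$ and $E^s$.

Suppose that the binding $K$ is as in the statement. By Theorem~\ref{thm:C}, it has a component $K_0$ of dimension $3$. The invariant bundle $TK_0/\R X$ is contained in $TM/\R X\cong E^s\oplus E^u$, so none of its non-zero vectors has a bounded orbit. A linear flow with this property over a compact minimal set is hyperbolic \cite{SackerSell}. Thus any minimal subset of $K_0$ is a hyperbolic set for the flow on $K_0$, and the closing lemma in $K_0$ gives a closed orbit $\gam\subset K_0$.

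Along $\gam$, the plane $TK_0/\R X$ is $E^u$ or $E^s$, say $E^u$. Then $\gam$ is repelling in $K_0$, so a neighborhood of $\gam$ in $K_0$ lies in the local weak unstable manifold of $\gam$. Both have dimension $3$, and therefore $K$ contains a non-empty open subset of a strong unstable leaf. Such a set contains a point with dense forward orbit, contradicting $K\neq M$. The case of $E^s$ is symmetric.
\end{proof}

\section{Existence of nice sets}\label{sec:nice}

In this section we prove Proposition~\ref{prop:nice}. The argument has three steps.
\begin{enumerate}
\item Every unstable path of a definite size contains a point whose forward orbit avoids a given small ball (Lemma~\ref{lem:avoid}).
\item Hence the points that eventually avoid the ball separate an unstable leaf into small pieces (Lemma~\ref{lem:separate}).
\item The product of such a piece with its stable counterpart is nice.
\end{enumerate}

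\begin{lemma}\label{lem:avoid}
There exist $\sig_0,\rho>0$ with the following property. Let $p\in M$, and let $\alpha$ be a path in a strong unstable leaf whose endpoints are at $d^u$-distance at least $\sig_0$. Then $\alpha$ contains a point $y$ such that $\ph_ty\notin B(p,\rho)$ for all $t\geq0$.
\end{lemma}

\begin{proof}
Let $\sig_*$ be as in (H1), and put $\sig_1=\sig_*/(2C_0)$. Choose $L>0$ so large that, for $m=\lceil L/\sig_*\rceil$, we have
\[
C_0^{-1}e^{\lam L}\geq2m+1 .
\]
Set $\sig_0=\sig_1/(2m+1)$, and let $\rho$ be given by (H1) for $\eta=e^{-\Lam L}\sig_0/2$. We call a path in a strong unstable leaf \emph{long} if its endpoints are at $d^u$-distance at least $\sig_0$.

\textbf{Claim:} If $\alpha$ is long, then $\ph_L\alpha$ has a long subpath $\alpha'$ such that $\ph_{-t}\alpha'$ is disjoint from $B(p,\rho)$ for all $t\in[0,L]$.

The endpoints of $\ph_L\alpha$ are at distance at least $C_0^{-1}e^{\lam L}\sig_0\geq\sig_1$. Let $f$ be the $d^u$-distance to its initial point, and let $\beta$ be its initial subpath up to the first time that $f=\sig_1$. Divide $[0,L]$ into intervals $I_1,\dots,I_m$ of length at most $\sig_*$, and set
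\[
Y_i=\{y\in\beta:\ph_{-t}y\in B(p,\rho)\text{ for some }t\in I_i\}.
\]
Let $y,y'\in Y_i$, with corresponding times $t,t'$. Then
\[
d^u(\ph_{-t}y,\ph_{-t}y')\leq2C_0\sig_1=\sig_*,\qquad d\big(\ph_{-t}y,\ph_{t-t'}(\ph_{-t}y')\big)<2\rho .
\]
By (H1) we get $d^u(\ph_{-t}y,\ph_{-t}y')<\eta$, and hence $d^u(y,y')<\sig_0/2$. So $f(Y_i)$ has diameter at most $\sig_0/2$.

Divide $[0,\sig_1]$ into $2m+1$ closed intervals of length $\sig_0$. Each set $f(Y_i)$ meets at most two of them, so one interval $I$ misses all these sets. There is a subpath $\alpha'$ of $\beta$ along which $f$ stays in $I$ and goes from one endpoint of $I$ to the other. This subpath is long and avoids every $Y_i$, which proves the claim.

Starting from $\alpha_0=\alpha$, the claim gives long paths $\alpha_{j+1}\subset\ph_L\alpha_j$ for all $j\geq0$. The paths $\ph_{-jL}\alpha_j$ are nested compact subpaths of $\alpha$, and any point in their intersection is as required.
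\end{proof}

We decrease $\rho$, and increase $\sig_0$, so that the lemma also holds for the time-reversed flow.

\begin{lemma}\label{lem:separate}
For any $p,x\in M$ and $\sig>0$, there exist $T>0$ and an open subset $D^u$ of $W^u(x)$ such that
\[
B^u(x,\sig)\subset D^u\subset B^u(x,2\sig),
\]
and $\ph_tu\notin B(p,\rho)$ for all $u\in\partial D^u$ and $t\geq T$.
\end{lemma}

\begin{proof}
All topological notions here refer to the leaf $W^u(x)$. Choose $T>0$ with $C_0^{-1}e^{\lam T}\sig\geq\sig_0$, and consider the closed set
\[
Z=\{u\in W^u(x):\ph_tu\notin B(p,\rho)\text{ for all }t\geq T\}.
\]
By Lemma~\ref{lem:avoid}, applied after flowing for time $T$, every path in $W^u(x)$ with endpoints at distance at least $\sig$ meets $Z$.

Let $D^u$ be the union of $B^u(x,\sig)$ with all components of $W^u(x)\setminus Z$ that meet this ball. These components are open and path connected. Hence $D^u$ is open, and it is contained in $B^u(x,2\sig)$.

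Suppose that some $u\in\partial D^u$ is not in $Z$. The component of $W^u(x)\setminus Z$ containing $u$ is a neighborhood of $u$, so it meets $D^u$. It is then one of the components used to define $D^u$. This gives $u\in D^u$, which is impossible because $D^u$ is open. Thus $\partial D^u\subset Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nice}]
Let $S$ be a $\rho$-transversal at $p$, and let $x\in\intr S$. Take a $(\rho/2)$-box $h:B^u\times B^s\times J\to M$ at $x$, and fix $0<\eta<\kappa$ with $\pm\eta\in J$. For small $\sig>0$, let $D^u\subset W^u(x)$ be given by Lemma~\ref{lem:separate}, and let $D^s\subset W^s(x)$ be given by its time-reversed version. We may use the same $T$ for both. Define
\[
R=h\big(D^u\times D^s\times(-\eta,\eta)\big),\qquad D=S\cap R .
\]
Then $D$ is an open neighborhood of $x$ in $S$. As $\sig\to0$, the compact set $\ov R$ shrinks to the orbit segment $\ph_{[-\eta,\eta]}(x)$, which meets $S$ only at $x$. For $\sig$ small, $S\cap\ov R$ is therefore contained in any prescribed neighborhood of $x$ in $\intr S$, and it misses the two faces $t=\pm\eta$ of $\ov R$.

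It follows that each $y=h(u,v,t)\in\partial D$ has $u\in\partial D^u$ or $v\in\partial D^s$. In the first case, for all $s\geq T$ the point $\ph_sy$ is within $\rho/2$ of $\ph_su\notin B(p,\rho)$, by \eqref{eq:shadow}. Hence $y\in\partial^+D$. In the second case we get $y\in\partial^-D$ in the same way. Thus $D$ is nice.
\end{proof}

\end{document}
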